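\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\renewcommand{\d}{{\rm d}}\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\bfe}{{\mathbf e}}
\newcommand{\Lb}{\mathbb L}\newcommand{\Kcal}{\mathcal K}\newcommand{\Ocal}{\mathcal O}
\newcommand{\Rcal}{\mathcal R}\newcommand{\Ecal}{\mathcal E}\newcommand{\uu}{\underline u}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title[Planar intersections and mean curvature flow]{Percolation of planar Brownian intersections and mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
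\subjclass[2020]{60J65, 60J55, 60G60, 60K35, 53E10}
\keywords{Intersection of Brownian paths, occupation field, Gaussian free field, percolation, mean curvature flow}

\begin{abstract}
We consider $p\ge2$ independent discrete Gaussian free fields in a large planar box. They are signed square roots of the occupation fields of $p$ independent critical ensembles of Brownian loops and excursions on the cable system. We prove that, on the scale of the standard deviation, the percolation of the $\R^p$-valued field is governed by mean curvature flow in $\R^p$. For every uniformly continuous $f\colon\R^p\to\R$, the highest level at which $f$ of the normalised field crosses a macroscopic rectangle converges to the solution at time one of the level-set equation with initial datum $f$. No convexity is assumed, and the flow may become singular.

Our second result is the exact percolation threshold for the intersection of the $p$ ensembles. The critical surface is the self-similar solution that comes out of the positive orthant. We also find the highest level that the local times of $p$ independent random walks exceed simultaneously along a crossing at large times, and the critical radius in a problem of Aru, Garban and Sep\'ulveda. For the ranges of the walks alone, without the loops, we obtain only the subcritical half of the threshold statement.
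\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Intersections and occupation fields.}
The common points of $p$ independent planar Brownian paths carry a natural measure, which is formally the product of the $p$ occupation densities; see \cite{Ch10}. K\"onig and Mukherjee \cite{KM13} gave this product a rigorous meaning at large times. In their large-deviation principle the state of the system is the vector $(\psi_1,\dots,\psi_p)$ of the square roots of the occupation densities, and the intersection measure has density $\prod_i\psi_i^2$. Mori \cite{Mo20} and Park \cite{Pa26} extended the principle to unbounded domains and to the whole space.

These results locate the mass of the intersection. We ask about its geometry: when does the intersection, seen at resolution $1/n$, contain a macroscopic connected set? In the setting described next, the answer again depends on the vector of square roots. It is not given by their product, but by a geometric evolution equation in the space $\R^p$ in which this vector lives.

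Let $p\geq2$ and $V_n=[-n,n]^2\cap\Z^2$. Let $\phi=(\phi_1,\dots,\phi_p)$ consist of independent discrete Gaussian free fields on $V_n$. That is, $\phi$ vanishes on the boundary and has density proportional to $\exp\{-\frac12\sum_{\{x,y\}}|\phi(x)-\phi(y)|^2\}$, the sum running over the edges. In the bulk, each $\phi_i(x)$ has variance $T_n+O(1)$, where
$$T_n=\frac1{2\pi}\log n .$$

Identify the boundary of $V_n$ to one vertex. Start a random walk there, let it jump across each adjacent edge at rate one, and stop it when it has spent time $t$ at the boundary. Let $L^t(x)$ be the time it has spent at $x$. By the generalised Ray--Knight theorem \cite{EKMRS00},
\begin{equation}\label{RK}
L^t+\tfrac12(\phi')^2\ \overset{\rm law}=\ \tfrac12(\phi_1+a)^2,\qquad a=\sqrt{2t},
\end{equation}
where $\phi'$ is a scalar free field independent of the walk.

Now replace each edge by a unit interval and the walk by Brownian motion on this cable system. Add to its excursions from the boundary an independent Brownian loop soup of the critical intensity $\frac12$. We call the result the {\it ensemble of height $a$}. Its occupation field has the law of $\frac12(\tilde\phi_1+a)^2$, where $\tilde\phi_1$ interpolates $\phi_1$ by standard Brownian bridges; see \cite{Lu16} and \cite[Section 2]{ALS20}. The {\it range} $\Rcal$ of the ensemble is the set of closed edges on which the occupation field has no zero. It contains every edge traversed by the walk. Given $\phi_1$, the edges belong to $\Rcal$ independently, with
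\begin{equation}\label{open}
\P\big(\{x,y\}\in\Rcal\,\big|\,\phi_1\big)=1-\exp\big\{-2\big[(\phi_1(x)+a)(\phi_1(y)+a)\big]_+\big\}.
\end{equation}

\subsection{Percolation of level sets.}
The percolation of a single field or ensemble is well understood on the scale that interests us. Macroscopic clusters appear at heights of order one, which are negligible compared with $\sqrt{T_n}$; see \cite{DL18,DW20,ALS20,DEPTV22,GNQ24}. This theory relies on level lines and on exact martingale formulas, which are specific to scalar fields.

Vector-valued fields behave differently. Aru, Garban and Sep\'ulveda \cite{AGS22} proved that, for $p\ge2$, the cluster of the boundary in $\{|\phi|\le R\}$ does not reach the bulk if $R^6=o(\log n)$. Their motivation was Polyakov's prediction \cite{Po75} that curvature of the target space generates a finite correlation length in two dimensions. Their work is the closest to ours that we know. We are not aware of an exact threshold for $\{|\phi|\le R\}$, for the intersection of two independent ranges, or for any other set that is not essentially a condition on one scalar field.

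\subsection{Main results: Mean curvature flow.}
By a {\it rectangle} $Q$ we mean a closed axis-parallel rectangle with a marked pair of opposite sides. A {\it crossing} is a path in $Q$ that joins the marked sides, and a {\it transversal} is one that joins the other two. We write $Q^*$ for $Q$ with the other marking. For continuous $F\colon Q\to\R$, planar duality gives
\begin{equation}\label{dual}
\Cr_Q(F):=\sup_{\text{crossings }\gamma}\ \min_\gamma F=\inf_{\text{transversals }\gamma^*}\ \max_{\gamma^*}F=-\Cr_{Q^*}(-F).
\end{equation}
For a function $F$ on the lattice, $\Cr^n_Q(F)$ is the maximum of $\min_\gamma F$ over the nearest-neighbour crossings $\gamma$ of $nQ\cap\Z^2$. `With high probability' means with probability tending to one.

For a uniformly continuous function $f\colon\R^p\to\R$, consider the equation
\begin{equation}\label{MCF}
\partial_tu=\frac12|\nabla u|\operatorname{div}\Big(\frac{\nabla u}{|\nabla u|}\Big)\quad\text{in }\R^p\times(0,\infty),\qquad u(\cdot,0)=f .
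\end{equation}
It has a unique viscosity solution $u=u_f$ that is uniformly continuous on each $\R^p\times[0,T]$; see \cite{ES91,CGG91,GGIS91,Gi06}. Every level set of $u$ moves with velocity equal to half its mean curvature vector, and $u_{-f}=-u_f$.

\begin{theorem}[Crossing levels]\label{main}
Let $f\colon\R^p\to\R$ be uniformly continuous, let $b\colon\R^2\to\R^p$ be continuous, and let $Q\subset(-1,1)^2$ be a rectangle. Then, in probability,
$$
\lim_{n\to\infty}\Cr^n_Q\Big(f\Big(b(\cdot/n)+\frac{\phi}{\sqrt{T_n}}\Big)\Big)=\Cr_Q\big(u_f(b(\cdot),1)\big).
$$
In particular, the limit is $u_f(b,1)$ if $b$ is constant.
\end{theorem}

To be more explicit, suppose we want to know whether the sites at which the normalised field lies in a given region of $\R^p$ percolate. We let the boundary of the region move by mean curvature for one unit of time. There is percolation if the mean $b$ is then inside the region, and none if it is outside. The theorem remains valid when the flow develops singularities or changes the topology of the region.

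For intersections, the relevant region is an orthant. Let $u_\wedge$ be the solution of \eqref{MCF} for $f(b)=\min_ib_i$, and put
$$\sigma_p=-u_\wedge(0,1).$$
By uniqueness, $u_\wedge(b,t)=\sqrt t\,u_\wedge(b/\sqrt t,1)$ and $u_\wedge(b+s(1,\dots,1),t)=u_\wedge(b,t)+s$. Hence $\{u_\wedge(\cdot,1)=0\}$ is a graph over the hyperplane orthogonal to $(1,\dots,1)$, and it expands self-similarly under the flow. We will see that $0<\sigma_2\le\sigma_p\le\sqrt{p-1}$, and that $\sigma_2\approx0.52$ is the unique positive solution of
\begin{equation}\label{sigma2}
\int_0^1\frac{\d z}{\sqrt{1-z^2+\sigma^{-2}\log(1/z)}}=\frac\pi4 .
\end{equation}

\begin{theorem}[Percolation threshold of the intersection]\label{inter}
Let $\alpha\in(0,\infty)^p$, and let $\Rcal_1,\dots,\Rcal_p$ be the ranges of independent ensembles of heights $\alpha_i\sqrt{T_n}$. For every rectangle $Q\subset(-1,1)^2$,
$$
\lim_{n\to\infty}\P\Big(\bigcap_{i=1}^p\Rcal_i\text{ contains a crossing of }nQ\cap\Z^2\Big)=
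\begin{cases}1&\text{if }u_\wedge(\alpha,1)>0,\\0&\text{if }u_\wedge(\alpha,1)<0.\end{cases}
$$
For equal heights the threshold is $\alpha_i=\sigma_p$, which corresponds to the time $t=\frac{\sigma_p^2}{4\pi}\log n$. If $u_\wedge(\alpha,1)<0$, then, with high probability, the sites visited by all of the $p$ underlying random walks contain no crossing either.
\end{theorem}

For $p=2$ the critical curve approaches the two axes at a Gaussian rate, so it is not a level set of the product $\alpha_1\alpha_2$. At larger times the loops become negligible, and we obtain an exact statement about the walks alone.

\begin{cor}[Random walks at large times]\label{walks}
Let $t/(\log n)^3\to\infty$, and let $L_1^t,\dots,L_p^t$ be the local times of $p$ independent walks. Then Theorem~\ref{main} holds with $\phi$ replaced by $(\sqrt{2L_i^t}-\sqrt{2t})_{i\le p}$. In particular, with an error $o(1)$ that vanishes in probability,
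$$\Cr_Q^n\big(\min_iL_i^t\big)=t-(\sigma_p+o(1))\sqrt{t\log n/\pi}.$$
\end{cor}

The choice $f(b)=\pm|b|$ identifies the critical radius in the problem of \cite{AGS22}.

\begin{cor}[Critical radius]\label{radius}
Let $R=\rho\sqrt{\log n}$ with $\rho>0$ fixed, and let $Q\subset(-1,1)^2$ be a rectangle. With high probability, $nQ\cap\Z^2$ is crossed by $\{|\phi|\le R\}$ and not by $\{|\phi|\geq R\}$ if $\rho^2>\frac{p-1}{2\pi}$, and the other way round if $\rho^2<\frac{p-1}{2\pi}$.
\end{cor}

One natural question remains open. For the ranges of the walks without the loops, at times of order $\log n$, Theorem~\ref{inter} gives only one bound, and we do not expect it to be sharp. We conjecture that the threshold is then obtained by adding the Bessel drift $-\sum_i(2b_i)^{-1}\partial_iu$ to the right-hand side of \eqref{MCF}.

\subsection{Heuristic derivation of the main results.}
Nothing in this section is used later. Put $N=\log n$. The normalised field resembles $N^{-1/2}h_N$, where $h_s$ collects the fluctuations on length scales above $\e^{-s}$. For every point $x$, the process $s\mapsto h_s(x)$ is a Brownian motion in $\R^p$.

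A scalar free field has level lines, along which this Brownian motion stays close to zero at all scales. Hence a crossing can freeze the vector field in any one direction. Suppose that it may choose the direction afresh at each point and each scale, and that it chooses the normal to a hypersurface. What remains is a Brownian motion with tangential noise. By It\^o's formula it leaves the hypersurface with velocity equal to minus half the mean curvature vector. For example, for concentric spheres $|h_s|^2$ grows like $(p-1)s$.

Thus, from coarse to fine scales, the field on the crossing runs backwards through a mean curvature flow. To end on $\{f=c\}$, it must start on the image of this set at time one. A transversal can follow the same strategy, so neither can do better.

The difficulty lies in the choice of directions. If we rotate the driving white noise pointwise, we obtain an exact scalar field, but we commit an error of order $N^{-1/2}$ per scale. Over $\tau N$ scales there are $\e^{2\tau N}$ points, and at the worst of them the errors add up to order $\tau\sqrt N$. This is the same order as the effect of the curvature. We remove the error by a nonlocal correction of the rotation. What is left is negligible for small $\tau$, and the short steps are then put together by the theory of viscosity solutions.

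\section{Crossing levels in the plane}\label{sec2}

In this section we prove a version of Theorem~\ref{main} for a smooth field that is exactly self-similar. The main step, Proposition~\ref{key}, is stated in Section~\ref{onestep} and proved in Section~\ref{sec3}. The passage to the lattice is made in Section~\ref{sec4}.

\subsection{Literature remarks on the proof.}
Diffusions with tangential noise were used to represent mean curvature flow in \cite{BCQ01,ST03}. The flow also arises from a two-person game \cite{KS06} and from majority voting on branching Brownian motion \cite{EFP17}. In physics it is the one-loop renormalisation flow of a Dirichlet boundary condition in the target space \cite{Le89}. Our last step follows the scheme of Barles and Souganidis \cite{BS91}: monotonicity and consistency imply convergence. The white-noise decomposition is the one commonly used for multiplicative chaos, see \cite{DRSV14}. The only input from conformal geometry is the level line of Schramm and Sheffield \cite{SS13}. The new ingredient is the construction of level lines that follow a curved hypersurface, by means of Lemma~\ref{iso}.

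\subsection{Decomposition into scales.}
Fix a smooth radial function $k\geq0$ on $\R^2$, with compact support in the open unit disc, such that $\int k^2=1$ and $\hat k>0$ everywhere. One may take a multiple of $(\chi*\chi)(x)\e^{-|x|^2}$ for a small radial bump function $\chi$. Put $k_{s,x}(y)=\e^sk(\e^s(y-x))$. Let $W$ be an $\R^p$-valued white noise on $\R\times\R^2$, and define
$$h_s(x)=\int_{[0,s]\times\R^2}k_{r,x}(y)\,W(\d r,\d y),\qquad s\ge0,\ x\in\R^2 .$$
We take a version all of whose spatial derivatives are jointly continuous. For fixed $x$, the process $s\mapsto h_s(x)$ is a standard Brownian motion. The field $(h_{j+s}-h_j)(x+\e^{-j}\,\cdot)$ has the law of $h_s$.

\begin{theorem}\label{plane}
Let $f$ and $b$ be as in Theorem~\ref{main}. For every rectangle $Q$, in probability,
$$\lim_{N\to\infty}\Cr_Q\big(f(b(\cdot)+N^{-1/2}h_N)\big)=\Cr_Q\big(u_f(b(\cdot),1)\big).$$
\end{theorem}

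Constants never depend on $Q$, although rates of convergence may. We write $Q_r$ for the closed $r$-neighbourhood of $Q$. For real $m\geq1$ put $\Lb_m=\e^{-m}\Z^2$. An {\it $m$-crossing} of $Q$ is a polygonal nearest-neighbour path in $\Lb_m$ that lies in $Q_1$ and contains a crossing of $Q$. For large $m$, the set $\Lb_m\cap Q_3$ has at most $\e^{3m}$ points.

We use the Borell--TIS inequality in the following form. Let $\mathfrak n$ be a seminorm of a centred Gaussian element, given as a supremum of countably many linear functionals. Assume that $\E\mathfrak n^2\le Km$, and that $\mathfrak n(F)^2\le K\|F\|^2$ for all $F$ in the Cameron--Martin space. Then
\begin{equation}\label{borell}
\P(\mathfrak n^2>36Km)\le\e^{-12m}.
\end{equation}
For the Euclidean norm of a vector with at most $m$ coordinates, the second assumption implies the first.

We measure the variation of $h_s$ near $x$ by
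$$\omega_s(x)=\sup_{z\in\R^2}\,(1+|z|)^{-2}\,\e^{-s}\,\big|\nabla h_s(x+\e^{-s}z)\big|.$$
Note that $\omega_s(x+\e^{-s}z)\le(1+|z|)^2\omega_s(x)$.

\begin{lemma}\label{osc}
There is $C_0\geq1$ such that, for every $Q$, with high probability as $m\to\infty$,
\begin{equation}\label{oscbd}
\sum_{1\le j\le m+1}\ \sup_{s\in[j-1,j]}\omega_s(x)^2\le C_0m\qquad\text{for all }x\in\Lb_m\cap Q_3 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, and denote the $j$-th summand by $\bar\omega_j^2$. Put $Z_s(z)=\e^{-j}(\nabla h_s)(x+\e^{-j}z)$. By Sobolev's inequality on unit discs,
$$\bar\omega_j^2\le C\sum_{|\beta|\le2}\int(1+|z|)^{-4}\sup_{s\le j}|\partial^\beta Z_s(z)|^2\,\d z .$$
Each $\partial^\beta Z_s(z)$ is a martingale in $s$, with variance at most $C\int_0^j\e^{2(r-j)}\d r\le C$ at time $j$. Doob's inequality gives $\E\bar\omega_j^2\le C$.

If $W$ is replaced by a function $F=(F_r)_r\in L^2$, then $\bar\omega_j\le C\int_0^j\e^{r-j}\|F_r\|_2\,\d r$. Hence $\sum_j\bar\omega_j^2\le C\|F\|_2^2$. Now use \eqref{borell} and a union bound.
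\end{proof}

\subsection{Level lines along a hypersurface.}\label{onestep}
Let $M$ be the boundary of a smooth bounded domain in $\R^p$, and let $d$ be the signed distance to $M$, positive inside. On $M$, the vector
$$\mathbf v=\tfrac12(\Delta d)\,\nabla d$$
is minus half the mean curvature vector. For small $\theta\geq0$, the set $M_\theta=\{y+\theta\mathbf v(y)\colon y\in M\}$ is again a smooth compact hypersurface.

\begin{prop}[One step]\label{key}
Let $b_0\in M$ and $\eps>0$, and put $Y_s(x)=b_0+N^{-1/2}h_s(x)$. There is $\tau_0>0$ such that the following holds for every $\tau\in(0,\tau_0]$ and every $Q$. With $m=\tau N$, and with high probability as $N\to\infty$, there is an $m$-crossing of $Q$ each of whose vertices $x$ satisfies
\begin{enumerate}
\item[(i)] $\dist(Y_s(x),M)\le1$ for all $s\le m$;
\item[(ii)] $\dist(Y_j(x),M_{j/N})\le\eps\tau$ for all but at most $m^{2/3}$ of the integers $j\in[1,m]$.
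\end{enumerate}
\end{prop}

\begin{cor}\label{ball}
There is $C_1$ such that, for every $Q$, with high probability as $m\to\infty$, there is an $m$-crossing $\gamma$ of $Q$ with $|h_s(y)|\le C_1\sqrt m$ for all $s\le m$ and all points $y\in\gamma$.
\end{cor}

\begin{proof}
Apply (i) to a unit sphere through $b_0=0$, with $\eps=1$ and $N=m/\tau_0$. This gives the bound at the vertices. If $y$ lies on an edge at $x$, then $|h_s(y)-h_s(x)|\le4\omega_s(x)$, and we use \eqref{oscbd}.
\end{proof}

\subsection{A dynamic programming inequality.}
Fix $f$, and let $\varpi$ be a continuous nondecreasing modulus of continuity for $f$ of at most linear growth. For $b\in\R^p$ and $t\geq0$ put
$$X_N^Q(b,t)=\Cr_Q\big(f(b+N^{-1/2}h_{tN})\big).$$
Call a point of $\R^p\times[0,\infty)$ {\it $c$-good} if it has a relative neighbourhood $\Ocal$ such that, for every rectangle $Q$,
$$\lim_{N\to\infty}\ \sup_{(b,t)\in\Ocal}\P\big(X_N^Q(b,t)<c\big)=0 .$$
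Let $\uu(b,t)=\uu_f(b,t)$ be the supremum of those $c$ for which $(b,t)$ is $c$-good. This function is lower semicontinuous.

Corollary~\ref{ball} with $m=(t+\delta)N$ shows that $(b,t)$ is $c$-good for $c=f(b)-\varpi(\delta+C_1\sqrt{t+\delta})$ and every $\delta>0$. By \eqref{dual} we have $\uu_f\le-\uu_{-f}$. Together,
\begin{equation}\label{apriori}
|\uu(b,t)-f(b)|\le\varpi(C_1\sqrt t).
\end{equation}

Let $R_1,\dots,R_4$ be the rectangle $[-6,6]\times[2,6]$ and its rotations about the origin by right angles, each with its short sides marked. A path $\gamma^*$ from $(-2,2)^2$ to the complement of $[-6,6]^2$ contains a transversal of some $R_i$. Hence, for continuous $F$,
\begin{equation}\label{frame}
\max_{\gamma^*}F\ge\min_{i\le4}\Cr_{R_i}(F).
\end{equation}

\begin{lemma}\label{DP}
Let $b_0\in\R^p$ and $0<\tau<t_0$, and let $\Kcal\subset\R^p\times(0,\infty)$ be compact. Put $m=\tau N$. Assume that, for every $Q$, with high probability there is an $m$-crossing of $Q$ each of whose vertices $x$ satisfies
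$$\big(b_0+N^{-1/2}h_j(x),\ t_0-j/N\big)\in\Kcal$$
for all but at most $m^{2/3}$ of the integers $j\in[m/2,m]$. Then $\uu(b_0,t_0)\ge\min_\Kcal\uu$.
\end{lemma}

\begin{proof}
Let $c<\min_\Kcal\uu$. Choose a compact neighbourhood $\Kcal'\subset\R^p\times(0,\infty)$ of $\Kcal$ on which $\uu>c$. Choose a neighbourhood $\Ocal$ of $(b_0,t_0)$ such that $\Kcal+\Ocal-(b_0,t_0)\subset\Kcal'$. By compactness,
$$q_N:=\sum_{i=1}^4\ \sup_{(b,t)\in\Kcal'}\P\big(X_N^{R_i}(b,t)<c\big)\longrightarrow0 .$$
Fix $Q$ and $(b,t)\in\Ocal$. All estimates below are uniform in $(b,t)$.

Let $x\in\Lb_m\cap Q_1$, and let $J$ be the set of multiples of $3$ in $[m/2,m]$. Put $y_j=b+N^{-1/2}h_j(x)$. Call $j\in J$ {\it admissible} if $(y_j,t-j/N)\in\Kcal'$. Say that $j$ {\it fails} if it is admissible and
$$\min_{i\le4}\ \Cr_{x+\e^{-j}R_i}\Big(f\big(y_j+N^{-1/2}(h_{tN}-h_j)\big)\Big)<c .$$
On these four rectangles, $h_{tN}-h_j$ depends only on the noise in
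$$\big\{(r,y)\colon r>j,\ \e^{-j}<|y-x|_\infty<7\e^{-j}\big\}.$$
These sets are disjoint for different $j\in J$. They are also disjoint from the cone $\{|y-x|<\e^{-r}\}$, and the noise in the cone determines $(h_s(x))_{s\geq0}$. Given this process, the failures are therefore independent, and by scaling each has probability at most $q_N$. The probability of at least $m/20$ failures is at most $2^mq_N^{m/20}$, which is below $\e^{-12m}$ for large $N$. So, with high probability, every $x\in\Lb_m\cap Q_1$ has fewer than $m/20$ failures. We may also assume \eqref{oscbd} and the existence of an $m$-crossing $\gamma$ as in the hypothesis.

Let $x$ be a vertex of $\gamma$. We have $\#J\ge m/6-1$. At most $m^{2/3}$ elements of $J$ are not admissible, and at most $C_0\sqrt m$ have $\omega_j(x)>m^{1/4}$. Hence some $j\in J$ is admissible, does not fail, and has $\omega_j(x)\le m^{1/4}$. For this $j$ we have $|h_j-h_j(x)|\le Cm^{1/4}$ on the four rectangles. Therefore $F=f(b+N^{-1/2}h_{tN})$ satisfies
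$$\min_{i\le4}\Cr_{x+\e^{-j}R_i}(F)\ge c-\varpi(Cm^{1/4}N^{-1/2})=c-o(1).$$

Any transversal $\gamma^*$ of $Q$ meets $\gamma$. So it comes within distance $\e^{-m}\le\e^{-j}$ of some vertex $x$, where $j$ is the scale chosen for $x$. For large $N$ it also leaves $x+\e^{-j}[-6,6]^2$. By \eqref{frame}, $\max_{\gamma^*}F\ge c-o(1)$. By \eqref{dual}, $X_N^Q(b,t)\ge c-o(1)$. Hence $(b_0,t_0)$ is $c'$-good for every $c'<c$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{plane}.}
We need two facts about \eqref{MCF}.

\smallskip
\noindent(V1) \cite[Proposition 2.2]{BG95}. A locally bounded lower semicontinuous function $v$ is a viscosity supersolution if and only if the following holds whenever $\varphi$ is smooth and $v-\varphi$ has a local minimum at a point with $t>0$. At that point, $\partial_t\varphi\ge\frac12|\nabla\varphi|\operatorname{div}(\nabla\varphi/|\nabla\varphi|)$ if $\nabla\varphi\ne0$, and $\partial_t\varphi\geq0$ if $\nabla\varphi=0$ and $\nabla^2\varphi=0$.

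\smallskip
\noindent(V2) \cite[Theorem 2.1]{GGIS91}. Let $v$ be lower semicontinuous on $\R^p\times[0,\infty)$ and of at most linear growth in space, locally uniformly in time. If $v$ is a supersolution and $v(\cdot,0)\ge f$, then $v\ge u_f$.

\begin{lemma}\label{super}
The function $\uu$ is a viscosity supersolution of \eqref{MCF}.
\end{lemma}

\begin{proof}
Let $\uu-\varphi$ have a local minimum at $(b_0,t_0)$, where $t_0>0$ and $\uu(b_0,t_0)=\varphi(b_0,t_0)=c_0$. After subtracting $|b-b_0|^4+|t-t_0|^4$ from $\varphi$, we may assume that $\uu>\varphi$ in $\Ocal\setminus\{(b_0,t_0)\}$, for an open neighbourhood $\Ocal$ of $(b_0,t_0)$. Suppose that the condition in (V1) is violated. We will find $\tau$ and a set $\Kcal$ as in Lemma~\ref{DP} with $\min_\Kcal\uu>c_0$, which is a contradiction.

{\it Case 1: $\nabla\varphi(b_0,t_0)\ne0$.} Near $b_0$, use $\varphi(\cdot,t_0)$ as one of $p$ smooth coordinates. This shows that there is a smooth bounded domain $D\subset\{\varphi(\cdot,t_0)>c_0\}$ with $\overline D\times\{t_0\}\subset\Ocal$, whose boundary $M$ agrees with $\{\varphi(\cdot,t_0)=c_0\}$ near $b_0$. For $y\in M$ near $b_0$,
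$$\frac{\d}{\d\theta}\Big|_{\theta=0}\varphi\big(y+\theta\mathbf v(y),t_0-\theta\big)=\Big[\frac12|\nabla\varphi|\operatorname{div}\frac{\nabla\varphi}{|\nabla\varphi|}-\partial_t\varphi\Big](y,t_0).$$
By assumption, this is at least some $4\beta>0$ on an open neighbourhood $M'$ of $b_0$ in $M$. Put
$$\Kcal=\big\{(b,t_0-\theta)\colon\theta\in[\tau/2,\tau],\ \dist(b,M_\theta)\le\eps\tau\big\}.$$
Let $(b,t_0-\theta)\in\Kcal$, and pick $y\in M$ with $|b-y-\theta\mathbf v(y)|\le\eps\tau$. If $y\in M'$, then
$$\uu(b,t_0-\theta)\ge\varphi(b,t_0-\theta)\ge c_0+2\beta\tau-C\eps\tau-C\tau^2\ge c_0+\beta\tau,$$
provided that first $\eps$ and then $\tau$ are chosen small. On the compact set $(M\setminus M')\times\{t_0\}$ we have $\uu>\varphi\ge c_0$. By lower semicontinuity, $\uu>c_0$ on a neighbourhood of this set. For small $\tau$, this neighbourhood contains the remaining points of $\Kcal$. Hence $\min_\Kcal\uu>c_0$. Proposition~\ref{key}(ii) verifies the hypothesis of Lemma~\ref{DP}.

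{\it Case 2: $\nabla\varphi=0$ and $\nabla^2\varphi=0$ at $(b_0,t_0)$.} Now $\partial_t\varphi(b_0,t_0)=-2\beta<0$. Put
$$\Kcal=\{b\colon|b-b_0|\le C_1\sqrt\tau\}\times[t_0-\tau,t_0-\tau/2].$$
Taylor's formula gives $\uu\ge\varphi\ge c_0+\beta\tau-o(\tau)$ on $\Kcal$ as $\tau\downarrow0$. Corollary~\ref{ball} verifies the hypothesis of Lemma~\ref{DP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
By Lemma~\ref{super}, \eqref{apriori} and (V2), we have $\uu\ge u_f$. So, for every constant $b$, every rectangle $R$ and every $\eps>0$,
\begin{equation}\label{const}
\Cr_R\big(f(b+N^{-1/2}h_N)\big)\ge u_f(b,1)-\eps\qquad\text{with high probability.}
\end{equation}

Now let $b$ be continuous, put $c=\Cr_Q(u_f(b(\cdot),1))$, and choose a crossing $\gamma_0$ of $Q$ on which $u_f(b(\cdot),1)\ge c-\eps$. For small $r>0$, cover $\gamma_0$ by finitely many squares $z_l+r(-2,2)^2$ with $z_l\in\gamma_0$. Apply \eqref{const} to the constants $b(z_l)$ and the rectangles $z_l+rR_i$. If $r$ is small enough, then, with high probability, $F=f(b(\cdot)+N^{-1/2}h_N)$ satisfies $\Cr_{z_l+rR_i}(F)\ge c-3\eps$ for all $l$ and $i$. Every transversal of $Q$ meets $\gamma_0$, so \eqref{frame} and \eqref{dual} give $\Cr_Q(F)\ge c-3\eps$.

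The upper bound is the lower bound for $-f$ and $Q^*$, by \eqref{dual} and $u_{-f}=-u_f$.
\end{proof}

\section{Proof of Proposition~\ref{key}: rotating the noise}\label{sec3}

In Section~\ref{scalar} we show that a scalar field has crossings along which it is small at almost all scales. In Section~\ref{isometry} we construct the corrected rotation. In Section~\ref{finish} we use it to compare the normal component of $h$ with an exact scalar field.

\subsection{A scalar level line at all scales.}\label{scalar}
Let $g$ have the law of one component of $h$.

\begin{lemma}\label{level}
There is $C_2\geq1$ such that, for every $Q$, with high probability as $m\to\infty$, there is an $m$-crossing of $Q$ each of whose vertices $x$ satisfies
$$\sup_{s\le m}|g_s(x)|\le C_2\sqrt m,\qquad\#\big\{j\in\Z\cap[1,m]\colon|g_j(x)|>m^{1/4}\big\}\le m^{2/3}.$$
\end{lemma}

\begin{proof}
{\bf Step 1: The level line.} Let $g_\infty$ be the limit of $g_s$ in the sense of distributions. The negative scales of the noise define the smooth field
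\begin{equation}\label{neg}
g^-(x)=\int_{(-\infty,0)\times\R^2}(k_{r,x}-k_{r,0})\,\d W .
\end{equation}
Modulo constants, $g_\infty+g^-$ has spectral density $\int_\R\e^{-2r}\hat k(\e^{-r}\xi)^2\,\d r=2\pi|\xi|^{-2}$. It is therefore a whole-plane Gaussian free field.

Say that $Q=[x_1,x_2]\times[y_1,y_2]$ with its vertical sides marked, and put $R=(x_1-1,x_2+1)\times(y_1,y_2)$. By the Markov property, the restriction of $g_\infty$ to $R$ is the sum of a zero-boundary free field $\Phi$ in $R$ and a continuous function on $R$.

By \cite[Theorem 1.1]{SS13}, $\Phi$ can be coupled with an SLE$_4$ curve $\Gamma$ that joins the midpoints of the vertical sides of $R$, in the following way. The curve is simple and lies in $R$ except for its endpoints. Moreover, $\Phi$ is the sum of a bounded function and a field $\Phi^\Gamma$ which, given $\Gamma$, is a zero-boundary free field in $R\setminus\Gamma$. Altogether,
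\begin{equation}\label{decomp}
g_\infty=\Phi^\Gamma+\mathfrak h\quad\text{in }R,
\end{equation}
where $\mathfrak h$ is a function that is almost surely bounded on compact subsets of $R$.

Let $\Gamma'$ be a subarc of $\Gamma$ that crosses the strip $[x_1-\frac12,x_2+\frac12]\times\R$ and stays in it. Let $j_0$ be the least positive integer with $3\e^{-j_0}<\dist(\Gamma',\partial R)$. For all large $m$ there is an $m$-crossing of $Q$ whose vertices lie within distance $2\e^{-m}$ of $\Gamma'$. It suffices to prove the two bounds for all $x\in\Lb_m\cap Q_1$ within this distance of $\Gamma'$.

{\bf Step 2: Averages near the curve.} Let $\psi$ be a smooth probability density supported in $\{\e^{-1}<|y|<1\}$. Put $\psi_{j,x}(y)=\e^{2j}\psi(\e^j(y-x))$, and let $A_j=\{\e^{-j-1}<|y-x|<\e^{-j}\}$. For $j_0\le j\le m-2$, every circle around $x$ in $A_j$ meets $\Gamma$. Hence a function $F\in C_c^\infty(R\setminus\Gamma)$ is bounded on such a circle by the integral of $|\nabla F|$ over the circle. This gives
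$$|\langle F,\psi_{j,x}\rangle|\le C\e^j\int_{A_j}|\nabla F|\le C\Big(\int_{A_j}|\nabla F|^2\Big)^{1/2}.$$
The annuli are disjoint, so $\sum_j\langle F,\psi_{j,x}\rangle^2\le C\|\nabla F\|_2^2$. Apply \eqref{borell} conditionally on $\Gamma$. It shows that $Z_j=\langle\Phi^\Gamma,\psi_{j,x}\rangle$ satisfies $\sum_{j_0\le j\le m-2}Z_j^2\le Cm$ with probability at least $1-\e^{-12m}$.

{\bf Step 3: Comparison with $g_j(x)$.} The variable $Z_j'=\langle g_\infty,\psi_{j,x}\rangle-g_j(x)$ is the integral of the noise against the kernel
$$\int\psi_{j,x}(x')\,k_{r,x'}\,\d x'-\mathbf 1_{\{r\le j\}}k_{r,x},\qquad r\geq0.$$
For fixed $r$, its $L^2$-norm is at most $C\e^{-|j-r|}$. For $r\le j$ this follows from the smoothness of $k$, and for $r>j$ from the bound $\|\psi_{j,x}\|_2\|k_{r,0}\|_1$. So $\sum_j(Z_j')^2\le C\|F\|_2^2$ when the noise is replaced by $F\in L^2$. By \eqref{borell}, $\sum_{j\le m}(Z'_j)^2\le Cm$ with probability at least $1-\e^{-12m}$.

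By a union bound, the estimates of Steps 2 and 3 hold with high probability for all the points $x$ in question. By \eqref{decomp},
$$|g_j(x)|\le\Xi+|Z_j|+|Z'_j|,\qquad j_0\le j\le m-2,$$
where $\Xi$ is an almost surely finite variable that does not depend on $m$ or $x$. With high probability, $\Xi\le\frac12m^{1/4}$ and $j_0\le\sqrt m$. Then $|g_j(x)|>m^{1/4}$ for at most $C\sqrt m$ values of $j$, and $|g_j(x)|\le C\sqrt m$ for all $j$ in the above range.

Finally, $\sup_{s\le j_0}\sup_{Q_1}|g_s|$ is almost surely finite. With high probability, the Brownian motions $g_\cdot(x)$, $x\in\Lb_m\cap Q_1$, oscillate by at most $C\sqrt m$ on every subinterval of $[0,m]$ of length three. This gives the bound for all $s\le m$.
\end{proof}

\subsection{An isometry that follows a field of directions.}\label{isometry}
Write $k_x=k(\cdot-x)$. Given a slowly varying field $\bfe$ of unit vectors, we look for an isometry that sends $k_x$ to $\bfe(x)k_x$, for all $x$ at once. Multiplication by $\bfe$ achieves this up to an error of the order of $|\nabla\bfe|$. The next lemma reduces the error by an arbitrarily large factor.

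\begin{lemma}\label{iso}
There is $C$, and for each $\eta\in(0,1)$ there is $C_\eta$, such that the following holds. Let $\bfe$ be a $C^1$ map from $\R^2$ to the unit sphere of $\R^{p+1}$, and let $O\subset\R^2$ be closed. Put
$$\ell(x)=\sup_z\,(1+|z|)^{-2}|\nabla\bfe(x+z)|,\qquad\ell^*=\sup_O\ell,$$
and assume that $C_\eta\ell^*\le1$. Then there is a linear isometry $U\colon L^2(\R^2)\to L^2(\R^2;\R^{p+1})$, depending measurably on $\bfe$, such that
\begin{equation}\label{isobd}
\|Uk_x-\bfe(x)k_x\|_2\le(C\eta+C_\eta\ell^*)\,\ell(x)
\end{equation}
whenever the unit disc around $x$ lies in $O$.
\end{lemma}

\begin{proof}
Let $\Pi(y)$ be the orthogonal projection onto $\bfe(y)^\perp$, and put $\mathsf t_x(y)=\Pi(y)\bfe(x)\,k_x(y)$. On the support of $k_x$ we have $|\bfe(x)-\bfe(y)|\le4\ell(x)$. Since $\Pi(y)\bfe(y)=0$ and $1-\bfe(x)\cdot\bfe(y)=\frac12|\bfe(x)-\bfe(y)|^2$, it follows that
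\begin{equation}\label{split}
|\mathsf t_x|\le4\ell(x)k_x,\qquad\|\bfe(x)k_x-\bfe\,k_x-\mathsf t_x\|_2\le8\ell(x)^2 .
\end{equation}
Differentiating in $x$ gives, in the same way, $\|\nabla_x\mathsf t_x\|_2\le C\ell(x)$. As $\ell(x+z)\le(1+|z|)^2\ell(x)$, we obtain
\begin{equation}\label{lip}
\big\|\mathbf 1_O(x+z)\,\mathsf t_{x+z}-\mathsf t_x\big\|_2\le C|z|(1+|z|)^2\ell(x)
\end{equation}
if the unit disc around $x$ lies in $O$. Indeed, if $x+z\notin O$, then $|z|\ge1$, and \eqref{split} applies.

Define $\mathsf TF=\int_OF(x')\,\mathsf t_{x'}\,\d x'$. By \eqref{split} and Young's inequality, $\|\mathsf T\|\le C\ell^*$. Fix a radial Schwartz function $\rho$ with $\int\rho=1$ and with $\hat\rho$ compactly supported, and put $\rho_\eta(z)=\eta^{-2}\rho(z/\eta)$. Since $\hat k$ is continuous and positive, the Fourier multiplier $\mathsf J$ with symbol $\hat\rho_\eta/\hat k$ is bounded. It satisfies $\mathsf Jk_x=\rho_\eta(\cdot-x)$.

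Put $A=\mathsf T\mathsf J$. If $C_\eta$ is large enough, then $\|A\|\le C_\eta\ell^*\le1$. Integrating \eqref{lip} against $\rho_\eta$ gives
\begin{equation}\label{Ak}
\|Ak_x-\mathsf t_x\|_2\le C\eta\,\ell(x),\qquad\text{and hence}\qquad\|Ak_x\|_2\le C\ell(x).
\end{equation}
Now define
$$UF=\bfe\,(1-A^*A)^{1/2}F+AF .$$
The first term is pointwise parallel to $\bfe$, and the second is pointwise orthogonal to $\bfe$. Hence $\|UF\|_2^2=\|F\|_2^2$. The square root is given by its power series, so $U$ is measurable in $\bfe$. Since $0\le1-\sqrt{1-\lambda}\le\lambda$ on $[0,1]$, the spectral theorem gives
$$\big\|(1-A^*A)^{1/2}k_x-k_x\big\|_2\le\|A^*Ak_x\|_2\le\|A\|\,\|Ak_x\|_2\le CC_\eta\ell^*\ell(x).$$
Together with \eqref{split} and \eqref{Ak}, this proves \eqref{isobd} after enlarging $C_\eta$.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{key}.}\label{finish}
In this section $C$ may depend on $M$. It does not depend on $\eta$, $\tau$, $N$ or $Q$.

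{\bf Step 1: The directions.} Let $G(\cdot,\theta)$ be the signed distance to $M_\theta$, positive inside. There are $\theta_0>0$ and $r_0\in(0,\frac12)$ such that $G$ is smooth on $\{|G|\le3r_0,\ 0\le\theta\le\theta_0\}$, with $|\nabla G|=1$ there. On $M\times\{0\}$ we have $\partial_\theta G=-\mathbf v\cdot\nabla d=-\frac12\Delta G$. Therefore
\begin{equation}\label{drift}
\big|\partial_\theta G+\tfrac12\Delta G\big|\le C(|G|+\theta)\qquad\text{on }\{|G|\le r_0,\ 0\le\theta\le\theta_0\}.
\end{equation}

In general the normal field does not extend to a field of unit vectors on all of $\R^p$, so we add one dimension. Let $\chi\colon\R\to[0,\pi/2]$ be smooth, equal to $\pi/2$ on $[-r_0,r_0]$, and supported in $(-2r_0,2r_0)$. Then
$$\mathbf n=\big(\sin(\chi(G))\,\nabla G,\ \cos(\chi(G))\big)$$
is a smooth map from $\R^p\times[0,\theta_0]$ to the unit sphere of $\R^{p+1}$, with bounded gradient. It equals $(\nabla G,0)$ on $\{|G|\le r_0\}$.

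Add an independent component to $W$. Call the resulting $\R^{p+1}$-valued noise $\overline W$, and the corresponding field $\bar h$. Let $\tau\le\theta_0$, and for $s\le m$ define
$$\bfe_s(y)=\mathbf n\big(Y_s(y),s/N\big).$$

{\bf Step 2: An exact scalar field.} Fix $\eta\in(0,1)$. Apply Lemma~\ref{iso}, rescaled to the length $\e^{-s}$, to $\bfe_s$ and $O=Q_2$. The rescaled version $\ell_s$ of $\ell$ satisfies
$$\ell_s(x)\le CN^{-1/2}\omega_s(x).$$
Let $U_s$ be the resulting isometry if $C_\eta\ell_s^*\le1$, and let $U_s$ be multiplication by $\bfe_s$ otherwise. This is a predictable process of isometries. For deterministic $F\in L^2([0,m]\times\R^2)$, put
$$\widetilde W(F)=\int_{[0,m]\times\R^2}(U_sF_s)(y)\cdot\overline W(\d s,\d y).$$
This is the terminal value of a continuous martingale whose total quadratic variation is the deterministic number $\|F\|_2^2$. Hence $\widetilde W(F)$ is centred Gaussian with this variance. As $\widetilde W$ is linear in $F$, it is a white noise. Consequently, the field
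$$g_s(x)=\int_{[0,s]\times\R^2}(U_rk_{r,x})(y)\cdot\overline W(\d r,\d y),\qquad s\le m,$$
has exactly the law of one component of $h$, and Lemma~\ref{level} applies to it.

{\bf Step 3: The error.} For $x\in\Lb_m\cap Q_1$, consider the continuous martingale
$$E_s(x)=g_s(x)-\int_0^s\bfe_r(x)\cdot\d\bar h_r(x).$$
Its quadratic variation is $\int_0^s\|U_rk_{r,x}-\bfe_r(x)k_{r,x}\|_2^2\,\d r$.

Assume \eqref{oscbd}. Every point of $Q_2$ is within distance $\e^{-m}$ of $\Lb_m\cap Q_3$. So $\sup_{Q_2}\omega_s\le4\sqrt{C_0m}$ for all $s\le m$, and $\ell_s^*\le C\sqrt\tau$. In addition, $\int_0^m\ell_s(x)^2\,\d s\le C\tau$. If $\tau$ is small, depending on $\eta$, then \eqref{isobd} applies at all times $s\le m$ and yields
$$\langle E(x)\rangle_m\le C\big(\eta+C_\eta\sqrt\tau\big)^2\,\tau .$$
Choose first $\eta$ and then $\tau_0$ so small that the right-hand side is at most $(\eps/15)^2\tau$ for $\tau\le\tau_0$. By the exponential martingale inequality,
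$$\P\Big(\sup_{s\le m}|E_s(x)|>\tfrac13\eps\tau\sqrt N,\ \ \langle E(x)\rangle_m\le(\eps/15)^2\tau\Big)\le2\e^{-25m/2}.$$
Hence, with high probability,
\begin{equation}\label{err}
N^{-1/2}\sup_{s\le m}|E_s(x)|\le\eps\tau/3\qquad\text{for all }x\in\Lb_m\cap Q_1 .
\end{equation}

{\bf Step 4: It\^o's formula.} Let $x\in\Lb_m\cap Q_1$ and $D_s=G(Y_s(x),s/N)$, so that $D_0=0$. Let $\zeta$ be the first time at which $|D_s|=r_0$, or $\zeta=m$ if there is no such time in $[0,m]$. For $s\le\zeta$,
$$D_s=N^{-1/2}\big(g_s(x)-E_s(x)\big)+\frac1N\int_0^s\big(\partial_\theta G+\tfrac12\Delta G\big)\big(Y_r(x),r/N\big)\,\d r .$$
Almost surely, this holds for all of these finitely many points $x$.

Assume \eqref{err}, and let $x$ be a vertex of the $m$-crossing that Lemma~\ref{level} provides for $g$. Put $\Theta=\sup_{s\le\zeta}|D_s|$. By \eqref{drift},
\begin{equation}\label{final}
|D_s|\le N^{-1/2}|g_s(x)|+\eps\tau/3+C\tau(\Theta+\tau),\qquad s\le\zeta .
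\end{equation}
The first term on the right is at most $C_2\sqrt\tau$. After decreasing $\tau_0$, we obtain $\Theta\le2C_2\sqrt\tau<r_0$. Hence $\zeta=m$. Since $M_\theta$ lies within distance $C\tau$ of $M$ for $\theta\le\tau$, this proves (i).

For all but $m^{2/3}$ of the integers $j\le m$ we have $|g_j(x)|\le m^{1/4}$. For these $j$, \eqref{final} gives
$$\dist(Y_j(x),M_{j/N})=|D_j|\le N^{-1/2}m^{1/4}+\eps\tau/3+C\tau^{3/2}.$$
This is at most $\eps\tau$ if $\tau_0$ is small and $N$ is large. This proves (ii). No choice of $\tau_0$ involved $Q$. \qed

\section{From the plane to the lattice: Proof of the main results}\label{sec4}

In this section $N=\log n$. We put $H(z)=(2\pi)^{-1/2}h_N(z/n)$, so that $H/\sqrt{T_n}=N^{-1/2}h_N(\cdot/n)$. At exceptional sites, $\phi$ and $H$ will differ by an amount of order $\sqrt N$, which is not negligible. We show that a crossing can go around these sites.

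\begin{lemma}\label{couple}
Let $B\subset(-1,1)^2$ be a closed square centred at the origin. One can couple $\phi$ and $h$ such that
$$\phi=H+D+\Upsilon\quad\text{on }nB\cap\Z^2 .$$
Here $D$ is a centred Gaussian field whose covariance operator on $\ell^2$ is bounded uniformly in $n$, and $\max_{nB\cap\Z^2}|\Upsilon|$ is tight.
\end{lemma}

\begin{proof}
We treat one component. Put $H^\infty=H+(2\pi)^{-1/2}h^-(\cdot/n)$, with $h^-$ defined as in \eqref{neg}. Modulo constants, $H^\infty$ has spectral density
$$S(\xi)=\frac1{2\pi|\xi|^2}\int_{|\xi|}^\infty\varrho\,\hat k(\varrho)^2\,\d\varrho .$$
This function equals $|\xi|^{-2}+O(1)$ near zero and decays rapidly at infinity. So the restriction of $H^\infty$ to $\Z^2$ has a spectral density $\widetilde S=|\xi|^{-2}+O(1)$ on $[-\pi,\pi]^2$.

The discrete free field $\phi^\infty$ on $\Z^2$, modulo constants, has spectral density $1/\lambda$, where $\lambda(\xi)=4\sum_i\sin^2(\xi_i/2)$. Again $1/\lambda=|\xi|^{-2}+O(1)$. Drive the spectral representations of the two lattice fields by the same noise. Then $\phi^\infty=H^\infty+D$ modulo constants, where $D$ is stationary with spectral density
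$$\big(\lambda^{-1/2}-\widetilde S^{1/2}\big)^2\le|\lambda^{-1}-\widetilde S|\le C .$$
Sample $h$ from its conditional law given $H^\infty|_{\Z^2}$ modulo constants.

By the Markov property, $\phi^\infty=\phi+\mathfrak h_n$ on $V_n$, where $\mathfrak h_n$ is discrete harmonic and, modulo constants, independent of $\phi$. For $x$ in the bulk, both $\phi^\infty(x)-\phi^\infty(0)$ and $\phi(x)-\phi(0)$ have variance $\frac1\pi\log(1+|x|)+O(1)$; see \cite[Chapter 4]{LL10}. Hence $\mathfrak h_n(x)-\mathfrak h_n(0)$ has bounded variance in the bulk. By the mean value inequality on a slightly larger square, the oscillation of $\mathfrak h_n$ on $nB$ is tight. So is that of $h^-(\cdot/n)$, and therefore that of $\Upsilon:=\phi-H-D$. Finally, the averages of $\phi$, $H$ and $D$ over $nB\cap\Z^2$ have bounded variance. Hence $\max|\Upsilon|$ is tight.
\end{proof}

We prove the lower bound in a stronger form, which we need for Theorem~\ref{inter}.

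\begin{prop}\label{lattice}
Let $f$, $b$ and $Q$ be as in Theorem~\ref{main}, and let $\eps,\kappa>0$. Mark each edge independently with probability at most $n^{-\kappa}$. With high probability, $nQ\cap\Z^2$ has a crossing that uses no marked edge and on which
$$f\big(b(\cdot/n)+\phi/\sqrt{T_n}\big)\ge\Cr_Q\big(u_f(b(\cdot),1)\big)-\eps .$$
\end{prop}

\begin{proof}
Put $c=\Cr_Q(u_f(b(\cdot),1))$. Let $Q'$ be obtained from $Q$ by moving both unmarked sides slightly inwards, so little that $\Cr_{Q'}(u_f(b(\cdot),1))>c-\eps/3$. Use Lemma~\ref{couple} for a square $B$ that contains $Q$ in its interior. By Theorem~\ref{plane}, with high probability there is a crossing $\gamma$ of $nQ'$ on which
\begin{equation}\label{gam}
f\big(b(\cdot/n)+H/\sqrt{T_n}\big)\ge c-\eps/2 .
\end{equation}

For a site $y$, put
$$\Ecal(y)=|D(y)|^2+\sup_{|z-y|_\infty\le1}|\nabla H(z)|^2+\sum_{y'\sim y}|\phi(y')-\phi(y)|^2 .$$
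We claim that there is $C_*$ such that, for every fixed integer $L$, with high probability,
\begin{equation}\label{energy}
\sum_{|y-x|_\infty\le L}\Ecal(y)\le C_*N\qquad\text{for all sites $x$ within distance one of }nQ .
\end{equation}
Apply \eqref{borell} with $m=N$ to each of the three terms. Their sums have expectation at most $CL^2$, which is at most $N$ for large $n$. The bound on the Cameron--Martin space holds with a constant that does not depend on $L$. For $D$ this is Lemma~\ref{couple}. For $\phi$, the Cameron--Martin norm is the Dirichlet norm. For $H$, use Sobolev's inequality on unit squares and the fact that the spectral density of $H$ is at most $S$, where $|\xi|^2(1+|\xi|^2)^2S(\xi)$ is bounded. A union bound over $O(\e^{2N})$ sites proves \eqref{energy}.

Put $K=\lceil3/\kappa\rceil$. By another union bound, with high probability none of the boxes in \eqref{energy} contains more than $K$ marked edges.

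We now use the Courant--Lebesgue argument. For $x$ as in \eqref{energy} and $1\le r\le L$, let $S_r$ be the lattice circuit $\{y\colon|y-x|_\infty=r\}$, and put $\Ecal_r=\sum_{y\in S_r}\Ecal(y)$. At most $K$ of these circuits contain a marked edge. With $\Sigma_L=\sum_{K<r\le L}1/r$, it follows from \eqref{energy} that one of the other circuits satisfies $r\Ecal_r\le C_*N/\Sigma_L$. Call it $S(x)$.

Suppose that $x$ is within $\ell^\infty$-distance $\frac12$ of $\gamma$. Then $\gamma$ meets $S(x)$ at a point $z$. Let $y$ be a site of $S(x)$ nearest to $z$. For every site $y'$ of $S(x)$, the Cauchy--Schwarz inequality gives
$$
\begin{aligned}
|\phi(y')-H(z)|&\le|\phi(y')-\phi(y)|+|D(y)|+|H(y)-H(z)|+|\Upsilon(y)|\\
&\le\sqrt{8r\Ecal_r}+2\sqrt{\Ecal_r}+\max|\Upsilon|\le5\sqrt{C_*N/\Sigma_L}+\max|\Upsilon| .
\end{aligned}
$$
Since $\Sigma_L\to\infty$, we can fix $L$ so large that, by \eqref{gam} and uniform continuity, with high probability $f(b(\cdot/n)+\phi/\sqrt{T_n})\ge c-\eps$ on all these circuits.

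Their union contains a crossing of $nQ\cap\Z^2$. Otherwise there would be a transversal dual path that crosses none of their edges. This path would meet $\gamma$, and so it would enter the interior of some $S(x)$. It could not leave again, which is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound is Proposition~\ref{lattice}. A lattice crossing and a lattice transversal have a site in common, so $\Cr^n_Q(F)\le-\Cr^n_{Q^*}(-F)$ for every $F$. The upper bound therefore follows from the lower bound for $-f$ and $Q^*$, together with \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inter}]
Put $\Psi_i=\phi_i+\alpha_i\sqrt{T_n}$. Take independent uniform variables $\xi_{i,e}$ on $[0,1]$. By \eqref{open}, we may let $e=\{x,y\}$ belong to $\Rcal_i$ if and only if $\xi_{i,e}>\exp\{-2[\Psi_i(x)\Psi_i(y)]_+\}$.

Assume that $u_\wedge(\alpha,1)=2\delta>0$. Mark $e$ if $\min_i\xi_{i,e}\le\e^{-2\delta^2T_n}=n^{-\delta^2/\pi}$. By Proposition~\ref{lattice}, with high probability there is an unmarked crossing on which $\min_i\Psi_i\ge\delta\sqrt{T_n}$. All its edges lie in $\bigcap_i\Rcal_i$.

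Assume that $u_\wedge(\alpha,1)<0$. Along a path in $\bigcap_i\Rcal_i$, each $\Psi_i$ has a constant sign $s_i\in\{\pm1\}$. By the comparison principle, $u_\wedge(\cdot,1)$ is nondecreasing in each coordinate. Hence $u_\wedge((s_i\alpha_i)_i,1)<0$ for each of the $2^p$ choices of signs. Theorem~\ref{main}, applied to the fields $s_i\phi_i$, shows that with high probability there is no crossing on which $\min_is_i\Psi_i>0$.

A site visited by the $i$-th walk is joined to the boundary by edges of $\Rcal_i$. So $\Psi_i>0$ there, and the last assertion follows. The threshold for equal heights follows from $u_\wedge(s(1,\dots,1),1)=s-\sigma_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{walks}]
By \eqref{RK}, we can couple the fields such that $2L_i^t=(\phi_i+a)^2-(\phi_i')^2$ for all $i$, with $a=\sqrt{2t}$. With high probability, all the free fields are bounded by $C\log n$. Since $a/(\log n)^{3/2}\to\infty$, we get
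$$\max_{V_n}\big|\sqrt{2L_i^t}-a-\phi_i\big|\le C(\log n)^2/a=o(\sqrt{T_n}).$$
This proves the first assertion. For $f=\min_ib_i$ it shows that the crossing level of $\min_i\sqrt{2L_i^t}$ is $a-(\sigma_p+o(1))\sqrt{T_n}$. Squaring gives the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{radius}]
The solutions of \eqref{MCF} for $f(b)=\pm|b|$ are $\pm\sqrt{|b|^2+(p-1)t}$. Apply Theorem~\ref{main} with $b=0$.
\end{proof}

\begin{proof}[Proof of \eqref{sigma2} and of the bounds on $\sigma_p$]
Since $-|b|\le\min_ib_i\le\min(b_1,b_2)$, the comparison principle gives $\sigma_2\le\sigma_p\le\sqrt{p-1}$.

Let $p=2$. A convex curve $\Gamma$ with inner normal $\nu$ gives a solution $\sqrt t\,\Gamma$ of the flow precisely when its curvature at each point $X$ equals $P=X\cdot\nu$. Write $\nu=(\cos\vartheta,\sin\vartheta)$, so that $X=P\nu+P'\nu^\perp$. The condition becomes $P''+P=-1/P$. Take the solution with $P(\pi/4)=\sqrt2\sigma$ and $P'(\pi/4)=0$. It satisfies
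\begin{equation}\label{first}
|X|^2=P^2+(P')^2=2\sigma^2+2\log(\sqrt2\sigma/P).
\end{equation}
Separating variables, we see that $P$ reaches zero when $|\vartheta-\pi/4|$ equals the integral in \eqref{sigma2}. This integral increases from $0$ to $\pi/2$ as $\sigma$ runs through $(0,\infty)$. So exactly one value of $\sigma$ makes $P$ vanish at $\vartheta=0$ and $\vartheta=\pi/2$.

For this value, the concavity of $P$ gives $0\le\vartheta P'\le P$ on $(0,\pi/4)$. Hence $\Gamma$ is asymptotic to the two positive half-axes, and by \eqref{first} it approaches them at a Gaussian rate. Define $u(b,t)$ as the unique $s$ with $b-s(1,1)\in\sqrt t\,\Gamma$. This is a smooth solution of \eqref{MCF} for $t>0$, with bounded nonvanishing gradient, and it tends to $\min(b_1,b_2)$ uniformly as $t\downarrow0$. So $u=u_\wedge$. Since $(\sigma,\sigma)\in\Gamma$, we conclude that $\sigma_2=\sigma$.
\end{proof}

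\end{document}
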